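\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rk}{Remark}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\D{{\mathbb D}}
\newcommand\J{{\mathcal J}}
\newcommand\N{{\mathcal N}}
\newcommand\U{{\mathcal U}}
\newcommand\W{{\mathcal W}}
\newcommand\p{\partial}
\newcommand\vp{\varphi}
\newcommand\om{\omega}
\newcommand\z{\zeta}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title{Density of superintegrable metrics\\ and polynomial integrals of Zoll surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A metric on a surface is superintegrable if its geodesic flow has three functionally independent integrals polynomial in momenta. We prove that every smooth Riemannian metric on a surface is, near each point, a $C^\infty$-limit of superintegrable metrics, and that these can be taken to be defined on the whole sphere. Globally, a limit of superintegrable metrics on $S^2$ is Zoll. We prove the converse for an open set of Zoll metrics, which contains all those of revolution and the whole LeBrun--Mason family. We also list the superintegrable spheres of revolution in all degrees.
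\end{abstract}

\section*{Introduction}

Which metrics on a surface have geodesic flows with integrals polynomial in momenta? We consider the extreme case of this question, that of \emph{superintegrable} metrics. These have two polynomial integrals which, together with the Hamiltonian, are functionally independent.

In low degree such metrics are scarce. Two linear integrals force constant curvature. The metrics with two additional quadratic integrals were listed by Darboux and K{\oe}nigs \cite{D}. Kruglikov \cite{Kr} characterized them, as well as the metrics with a single linear or quadratic integral, by explicit relations between differential invariants. For every fixed degree, the metrics with even one non-trivial integral are nowhere dense \cite{KM}.

On closed surfaces the subject has been developed under a symmetry assumption. Matveev and Shevchishin \cite{MS} found superintegrable spheres with a linear and a cubic integral. Explicit formulae and examples of higher degree followed \cite{VDS,N,V,DMPS}. All published examples known to us are surfaces of revolution, and even for these the classification in arbitrary degree is left open in \cite{DMPS}. The Zoll metrics of Kiyohara \cite{Ki} have one additional polynomial integral, but Matveev \cite{M} showed that they do not have two.

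Our main result is that the scarcity disappears once the degree is left free. \emph{Every point of every smooth Riemannian surface has a neighbourhood on which the metric is a $C^\infty$-limit of superintegrable metrics. The approximating metrics, together with their integrals, extend to the sphere} (Theorem \ref{local}). So no relation between differential invariants is necessary for superintegrability, and there are superintegrable spheres without Killing fields. The proof also shows that every smooth surface is locally isometric to a Zoll sphere.

Globally there is an obstruction: all geodesics of a closed superintegrable surface are closed (Theorem \ref{closed}). Near the round metric, and well beyond, it is the only one that survives in the limit. \emph{Superintegrable metrics are dense in an open set of Zoll metrics which contains all Zoll surfaces of revolution and all the metrics constructed by LeBrun and Mason in} \cite{LM2} (Theorem \ref{global}). In particular this covers the small deformations of Guillemin \cite{Gu}. We do not know whether this open set contains all Zoll metrics. On the way we describe the polynomial integrals of an arbitrary Zoll metric (Theorem \ref{crit}) and find all superintegrable spheres of revolution (Theorem \ref{rev}).

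The method combines two known tools. The first is the twistor correspondence of LeBrun and Mason \cite{LM1,LM2}, which encodes a Zoll metric by a totally real sphere $N$ in the complex quadric. We observe that the polynomial integrals are precisely the polynomials that are real on $N$. Hence the metric is superintegrable whenever $N$ is the image of the standard real sphere under a polynomial automorphism. The second tool is the approximation scheme of Anders\'en--Lempert and Forstneri\v c--Rosay \cite{AL,FR}, which supplies such automorphisms. To reach arbitrary metrics we use the transport twistor space of Bohr and Paternain \cite{BP} and its local coordinates \cite{BMP}, which we normalize symplectically.

The global results are proved in Sections \ref{S1}--\ref{S8}, and the local one in Sections \ref{S9}--\ref{S10}. We finish with a conjecture.

\section{Integrals and twistor maps}\label{S1}

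Metrics are Riemannian and $C^\infty$, and surfaces are connected. Convergence of metrics, maps and submanifolds is meant in the $C^\infty$ topology.

Let $SM$ be the unit circle bundle of $(M,g)$, $X$ the geodesic vector field and $\alpha$ the canonical 1-form, so that $X$ spans the kernel of $d\alpha$. If $M$ is oriented, let $V$ generate the rotation of the fibres. In an isothermal coordinate $w$, with $g=e^{2\lambda}|dw|^2$ and fibre coordinate $z=e^{i\vp}$, we have $V=\p_\vp$ and
\begin{equation}\label{frame}
\alpha=\tfrac12e^\lambda(z^{-1}dw+z\,d\bar w),\qquad X=\eta+\bar\eta,\qquad
\eta=e^{-\lambda}z(\p_w+i\lambda_w\p_\vp).
\end{equation}
Moreover $[\eta,\bar\eta]=\frac i2KV$, where $K$ is the curvature.

An \emph{integral} is a smooth complex function $u$ on $SM$ with $Xu=0$. Its \emph{modes} $u_k$ are the terms of its Fourier series along the fibres, $Vu_k=iku_k$. The words even and odd refer to $z\mapsto-z$. Let $\J_n$ be the space of real integrals that are homogeneous polynomials of degree $n$ in momenta. On $SM$ these are the real integrals with modes $-n,-n+2,\dots,n$ only. In particular, \emph{a real integral without modes below $-n$ is polynomial}: it lies in $\J_n\oplus\J_{n-1}$.

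The equations for $\J_n$ are of finite type \cite[\S1]{Kr}. So $\dim\J_n<\infty$, and a polynomial integral whose coefficients are flat at one point is zero. The Poisson bracket of integrals is given by $dF\wedge dG=\{F,G\}\,d\alpha$. Thus $g$ is superintegrable iff it has polynomial integrals with $\{F,G\}\not\equiv0$.

An integral without modes below $-n$ extends to the unit disc bundle $\D M=\{|z|\le1\}$, with a pole of order at most $n$ along $z=0$. By (\ref{frame}) the extension is annihilated by
\begin{equation}\label{cx}
\p_{\bar z}\qquad\text{and}\qquad
\Xi=z^2\p_w+\p_{\bar w}-(z^2\lambda_w-\lambda_{\bar w})\,z\p_z .
\end{equation}
These fields span the $(0,1)$-bundle of a complex structure on $\{|z|<1\}$ \cite{LM1,BP}.

Consider now the quadric $Q=\{\z\in\C^3:\z\cdot\z=1\}$, where the product is bilinear. Let $S^2=Q\cap\R^3$, $\sigma(\z)=-\z$ and $\z_\pm=\z_1\pm i\z_2$. The area form of $S^2$ extends to the holomorphic symplectic form
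$$
\om=\det(\z,\cdot,\cdot)=\frac{d\z_1\wedge d\z_2}{\z_3}=i\,\frac{d\z_-}{\z_-}\wedge d\z_3,\qquad \sigma^*\om=-\om .
$$
On the projective closure $\overline Q$ it has a double pole along the conic at infinity.

A \emph{twistor map} of $g$ is a smooth odd map $L:SM\to Q$ without modes below $-1$ such that $L^*\om=d\alpha$. Its components are integrals. Indeed, locally $L^*\om=dy_1\wedge dy_2$ with $dy_1,dy_2$ independent over $\C$, and $\iota_Xd\alpha=0$ gives $Xy_1=Xy_2=0$. For the round sphere the angular momentum is a twistor map.

\begin{lem}\label{recog}
Let $P\to M$ be a principal circle bundle over a surface, with generator $V$. Let $L:P\to Q$ be smooth, odd and without modes below $-1$, and put $\beta=\iota_VL^*\om$.

{\rm(a)} In a local trivialization, $\beta(v)$ has no modes below $-1$ for all $v\in T_mM$.

{\rm(b)} If $L^*\om$ is real and $\beta$ is nowhere zero, then $g=\beta^2+(\mathcal L_V\beta)^2$ is a metric on $M$, $P$ is its unit circle bundle, and $L$ is a twistor map of $g$.
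\end{lem}

\begin{proof}
On a fibre $L=az^{-1}+bz+\dots$, and $L\cdot L=1$ gives $2a\cdot b=1$. So $a\ne0$, say $a_3\neq0$. The function $\beta(v)=\om(\p_\vp L,\p_vL)$ is holomorphic for $0<|z|<1$. The formula $\om=d\z_1\wedge d\z_2/\z_3$ shows that it is $O(z^{-1})$, which proves (a).

In (b) this function is also real and odd. Hence $\beta=-\sin\vp\,\theta^1+\cos\vp\,\theta^2$ for a coframe $\theta^1,\theta^2$ on $M$. The form $\alpha=-\mathcal L_V\beta=\cos\vp\,\theta^1+\sin\vp\,\theta^2$ identifies $P$ with the unit cotangent bundle of $g=(\theta^1)^2+(\theta^2)^2$. The form $L^*\om-d\alpha$ is closed and annihilated by $V$, so it is invariant under rotations. Being odd, it vanishes.
\end{proof}

For $p\in SM$ the loop $e^{i\vp}\mapsto L(e^{i\vp}p)$ bounds a holomorphic disc $u_p$ in $\overline Q$. It satisfies $u_p(-z)=\sigma u_p(z)$ and meets the conic at infinity only at $z=0$, transversally. We call the $u_p$ the \emph{discs of} $L$.

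A smoothly embedded sphere $N\subset Q$ will be called \emph{admissible} if $\sigma N=N$ and $\om|_N$ is real and nowhere zero. Such a sphere is totally real, and it is Lagrangian for the real symplectic form $\Im\om$. In a $\sigma$-equivariant Weinstein neighbourhood, the admissible spheres near $N$ are the graphs of the differentials of small odd functions on $N$. In particular they are joined to $N$ by small isotopies of admissible spheres.

\section{Closed superintegrable surfaces}\label{S2}

Let $M$ be closed, and let $F,G$ be real polynomial integrals with $B=\{F,G\}\not\equiv0$. One expects all geodesics to be closed, cf.\ \cite{MS,VDS}. The zero set of $B$ requires an argument.

An orbit on which $B\ne0$ lies in a compact level set of $(F,G,B)$, along which $dF\wedge dG\ne0$. So it is a circle. The functions $F,G$ are coordinates on a transversal to it, so the return map is the identity. The period $\oint\alpha$ is locally constant, because $\iota_Xd\alpha=0$.

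Let $E$ be the set of points $m$ such that $B$ vanishes on all of $S_mM$. If $m\notin E$, the zeros of $B$ cut $S_mM$ into finitely many arcs, and the period is constant on each of them. By continuity all geodesics through $m$ are closed.

Suppose that a non-closed geodesic lies in $E$. By compactness it contains short segments that converge to a geodesic segment $c\subset E$, each of them meeting $c$ at most once. At all but countably many points of $c$, the normal to $c$ then contains other points of $E$ arbitrarily close to $c$. So all normal derivatives of the coefficients of $B$ vanish along $c$. Thus $B$ is flat there and $B\equiv0$, a contradiction.

Hence all geodesics are closed, and $M$ is $S^2$ or $\R P^2$ \cite[7.37]{Be}. On $S^2$ the metric is then \emph{Zoll}: all geodesics are simple and have the same length \cite{GG}. On $\R P^2$ it has constant curvature \cite{P}. We have proved:

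\begin{theorem}\label{closed}
A closed superintegrable surface is a Zoll sphere or a projective plane of constant curvature.
\end{theorem}

The geodesic flow of a Zoll sphere with geodesics of length $l$ is a free circle action on $SM\simeq\R P^3$, with Euler number $\pm2$. So $d\alpha$ has integral $\pm2l$ over the space of oriented geodesics, and the area of $M$ is $l^2/\pi$. Hence the lengths converge along a convergent sequence of Zoll metrics, and the limit is Zoll. In particular, \emph{a limit of superintegrable metrics on $S^2$ is Zoll}. Until Section \ref{S10} we scale Zoll metrics so that $l=2\pi$.

\section{Polynomial integrals of a Zoll metric}\label{S3}

We use the following theorem of LeBrun and Mason \cite{LM1}. It is summarized in the introduction of \cite{LM2} and in \cite[\S1.1.2]{BMP}.

\begin{quote}\it
For a Zoll sphere $M$ there are a smooth totally real $P\simeq\R P^2$ in $\C P^2$ and a smooth map $\D M/{\pm1}\to\C P^2$ with the following properties. The interior is mapped biholomorphically onto $\C P^2\setminus P$, and the zero section onto a smooth conic. On the boundary the map is the projection to the space of unoriented geodesics, which is thereby identified with $P$.
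\end{quote}

The double cover of $\C P^2$ branched along the conic is $\overline Q$. The complement of the zero section in $\D M/{\pm1}$ has fundamental group $\mathbb Z_4$, and so only one connected double cover. Hence the map lifts to an odd map $L:\D M\to\overline Q$. The lift identifies the space of oriented geodesics with a totally real sphere $N\subset Q$. It maps the interior biholomorphically onto $\overline Q\setminus N$, and the zero section onto the conic at infinity. Thus $L|_{SM}$ has no modes below $-1$.

\begin{lem}\label{poly}
The integrals without modes below $-n$ are exactly the functions $f\circ L$, where $f$ is a polynomial of degree at most $n$.
\end{lem}

\begin{proof}
The extension of such an integral to $\D M$ descends to a continuous function on $Q$. It is holomorphic off $N$, hence everywhere, since $N$ has real codimension 2. It has a pole of order at most $n$ along the conic at infinity, so it is a polynomial of degree at most $n$. The converse is clear.
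\end{proof}

On $SM$ we have $L^*\om=c\,d\alpha$, where $c$ is an integral. By (\ref{frame}), $d\alpha(V,\p_w)$ has only the mode $-1$. So $c$ has no negative modes by Lemma \ref{recog}(a), and it is constant by Lemma \ref{poly}. A totally real sphere has self-intersection $-2$. Therefore $N$ represents $\pm[S^2]$ in $H_2(Q)=\mathbb Z[S^2]$, and $\int_N\om=\pm4\pi$. Thus $c=\pm1$.

Replacing $L$ by $-L$ if necessary, we get a twistor map whose image $N=N(g)$ is admissible. We call $N(g)$ the \emph{twistor sphere} of $g$. By Lemma \ref{poly} with $n=1$, the map $L$ and the sphere $N(g)$ are unique up to $SO(3,\C)$. The same lemma gives the following criterion.

\begin{theorem}\label{crit}
For a Zoll metric $g$, the map $f\mapsto f\circ L$ identifies $\J_n(g)$ with the space of polynomials on $Q$ that have degree at most $n$, have the parity of $n$, and are real on $N(g)$. In particular, $g$ is superintegrable iff two algebraically independent polynomials are real on $N(g)$.
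\end{theorem}

\section{Digression I: Surfaces of revolution}\label{S4}

The Zoll metrics of revolution are \cite[4.13, 4.16]{Be}
\begin{equation}\label{funk}
g_h=\frac{(1+h(x))^2}{1-x^2}\,dx^2+(1-x^2)\,d\theta^2,
\end{equation}
where $h:[-1,1]\to(-1,1)$ is smooth and odd, and $h(1)=0$. On the hemisphere $x>0$ put $r=\sqrt{1-x^2}$ and $\mu(r)=(1+h)/x$. Then $g_h=\mu^2dr^2+r^2d\theta^2$. Let $\vp$ be the angle with $\p_r$, and let $t=-r\sin\vp$ be the Clairaut integral.

By Lemma \ref{poly}, $t=a\cdot L$ with $a\in\C^3$. The Hamiltonian field of $a\cdot\z$ is $a\times\z$. Its flow on $N$ corresponds to the rotations of the surface, so it has least period $2\pi$. Hence $a\cdot a=1$, and we may assume that $t=\z_3\circ L$. Then $L_\pm=\z_\pm\circ L$ depend on $\theta$ through the factors $e^{\pm i\theta}$, and $L_+L_-=1-t^2$.

The geodesics with a given value of $t$ form one orbit of the rotations. So, apart from the two points $\z_3=\pm1$,
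\begin{equation}\label{NR}
N=\{\z\in Q:\ \z_3=t\in(-1,1),\ \ |\z_-|^2=(1-t^2)R(t)\}
\end{equation}
for an even function $R>0$. At those two points the tangent plane of $N$ is totally real and invariant under rotations, so it is transverse to both axes $\z_\pm=0$. Therefore $R=|\z_-|/|\z_+|$ is bounded away from $0$ and $\infty$.

Over the hemisphere $L_-$ has no zeros on the unit circles, and over the pole it is a multiple of $z^{-1}$. By the argument principle $zL_-$ has no zeros on the closed discs over the hemisphere.

\begin{lem}\label{cap}
On a cap $r<r_0\le1$, any integral of the form $e^{-i\theta}f(r,\vp)$ without modes below $-1$ is a constant multiple of $L_-$.
\end{lem}

\begin{proof}
Its ratio to $L_-$ is a rotation invariant integral, hence a function of $t$. So the ratio is invariant under $\vp\mapsto\pi-\vp$. As it has no negative modes, it is constant on each fibre, and therefore constant.
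\end{proof}

The function $e^{-i\theta+u(r,\vp)}$ is an integral iff
\begin{equation}\label{lin}
r\cos\vp\;u_r-\sin\vp\;u_\vp=i\mu(r)\sin\vp .
\end{equation}
This equation is linear in the pair $(u,\mu)$. For $\kappa\in\C\setminus(1,\infty)$ and $r<1$ let $s=\sqrt{1-\kappa r^2}$, $\Re s>0$. Then (\ref{lin}) has the solution
$$
\mu_\kappa=1/s,\qquad u_\kappa=\log(\cos\vp-is\sin\vp)=-i\vp+\log\tfrac12\bigl(1+s+(1-s)e^{2i\vp}\bigr),
$$
which comes from the metric of constant curvature $\kappa$. The last logarithm is taken to vanish at $r=0$. It has no negative modes, since $|1-s|<|1+s|$.

\begin{theorem}\label{rev}
Up to scale, the superintegrable metrics on $S^2$ with a Killing field are the metrics {\rm(\ref{funk})} with $|h|<1$ and
\begin{equation}\label{h}
h(x)=x\sum_j n_j\Bigl(\frac1{\sqrt{1-\kappa_j(1-x^2)}}-1\Bigr).
\end{equation}
Here the sum is finite, the $n_j$ are rational, the $\kappa_j\in\C\setminus[1,\infty)$ are distinct and non-zero, and the set of pairs $(\kappa_j,n_j)$ is invariant under conjugation. The least degree of an integral functionally independent of the Hamiltonian and the Clairaut integral is
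$$
k_0\Bigl(1+2\max\Bigl\{\sum_{n_j>0}n_j,\ \sum_{n_j<0}|n_j|\Bigr\}\Bigr),
$$
where $k_0$ is the least common denominator of the $n_j$.
\end{theorem}

\begin{proof}
By Theorem \ref{closed} we need only consider the metrics (\ref{funk}). Decompose $\J_n\otimes\C$ into weight spaces of the rotations. Integrals of weight 0 are functions of $t$. So $g_h$ is superintegrable iff it has a non-zero polynomial integral of some weight $k>0$. By Lemma \ref{poly} such an integral is a polynomial $\z_+^kA(\z_3)$ whose conjugate on $N$ is a polynomial $\z_-^kB(\z_3)$. Its degree is $k+\max(\deg A,\deg B)$.

On $N$ we have $\bar\z_+=\z_-/R$, so the condition reads $\bar A=R^kB$. It can be satisfied iff $R^k$ is rational. Since $R$ is even and bounded away from $0$ and $\infty$, superintegrability is equivalent to
\begin{equation}\label{R}
R(t)=C\prod(1-\kappa_jt^2)^{n_j}
\end{equation}
with $\kappa_j,n_j$ as in the theorem. The formula for the degree follows as well.

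It remains to show that (\ref{R}) is equivalent to (\ref{h}). The pair
$$
\tilde u=u_1+\sum n_j(u_{\kappa_j}-u_0),\qquad \tilde\mu=\mu_1+\sum n_j(\mu_{\kappa_j}-\mu_0)
$$
solves (\ref{lin}), and (\ref{h}) says that $\mu=\tilde\mu$. From $u_\kappa(r,\vp)+u_\kappa(r,-\vp)=\log(1-\kappa t^2)$ we get $|e^{\tilde u}|^2=(1-t^2)\prod(1-\kappa_jt^2)^{n_j}$.

If (\ref{h}) holds, then $L_-$ is a multiple of $e^{-i\theta+\tilde u}$ by Lemma \ref{cap}, and (\ref{R}) follows. Conversely, assume (\ref{R}) and write $L_-=e^{-i\theta+u}$. On each closed disc $e^{u-\tilde u}$ is holomorphic, has no zeros, and has constant modulus on the boundary. So $u-\tilde u$ depends only on $r$. Then (\ref{lin}) gives $r\cos\vp\,(u-\tilde u)_r=i(\mu-\tilde\mu)\sin\vp$, whence $\mu=\tilde\mu$.
\end{proof}

{\bf Example.} The least degree is 3 for $(n_j)=(1,-1)$ and $(n_j)=(\pm1)$. This is the two-parameter family of \cite{DMPS}. It is 4 for $(n_j)=(\frac12,-\frac12)$ and $(n_j)=(\pm\frac12)$; spheres with a linear and a quartic integral were found in \cite{N}.

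\section{Deformations of the twistor sphere}\label{S5}

We need the correspondence between $g$ and $N(g)$ to be continuous in both directions. The first direction is the perturbation argument of \cite{LM1,LM2}, applied at an arbitrary Zoll metric.

\begin{prop}\label{stab}
Let $g$ be a Zoll metric with twistor map $L$ and twistor sphere $N$, and let $N_j\to N$ be admissible. For large $j$ there are metrics $g_j\to g$ with twistor maps $L_j\to L$ taking values in $N_j$. Any holomorphic disc $u$ with boundary on $N_j$ and $u(-z)=\sigma u(z)$ that lies in a fixed small $C^2$-neighbourhood of the discs of $L$ is a disc of $L_j$.
\end{prop}

\begin{proof}
Let $u$ be a disc of $L$. The functions $\om(\p_\vp u,\p_vu)$, $v\in T_mM$, span $\langle z,z^{-1}\rangle$ over $\C$. So $u$ is an immersion. As $\om$ has a double pole at infinity, the map $\xi\mapsto z\,\om(\p_\vp u,\xi)$ trivializes the normal bundle of $u$. It takes the boundary condition $TN$ to $z\R$.

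Thus the tangent and the normal line bundle of the disc both have Maslov index 2. The Cauchy--Riemann operator of each is onto, with a 3-dimensional kernel \cite[C.1.10]{McS}. Hence the operator of $(u^*T\overline Q,TN)$ is onto, and so is its restriction to equivariant sections. The equivariant tangent solutions are the multiples of $\p_\vp u$. The normal solutions have $\om(\p_\vp u,\xi)\in\langle1,\cos\vp,\sin\vp\rangle$, and equivariance removes the constants. So the equivariant kernel is 3-dimensional and consists of the variations of $u_p$ with $p\in SM$.

Choose $\sigma$-equivariant diffeomorphisms of $\overline Q$ that tend to the identity and take $N$ to $N_j$. They turn the change of boundary condition into a small change of the complex structure. In a H\"older space of equivariant discs, take slices through the $u_p$ that are $L^2$-orthogonal to the kernels. The implicit function theorem gives a unique small solution $u_{j,p}$ in each slice, and every nearby solution lies in one of the slices. By elliptic regularity $u_{j,p}(z)$ is smooth in $(p,z)$ and converges to $u_p(z)$. By uniqueness $u_{j,e^{i\vp}p}(z)=u_{j,p}(e^{i\vp}z)$.

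Put $L_j(p)=u_{j,p}(1)\in N_j$. The disc $u_{j,p}$ meets the conic at infinity once, and by symmetry it does so at $z=0$. So $L_j$ is odd and has no modes below $-1$. Lemma \ref{recog}(b) provides the metrics $g_j\to g$.
\end{proof}

\begin{prop}\label{cont}
Let $g_j\to g$ be Zoll metrics. After passing to a subsequence and acting by $SO(3,\C)$, we have $N(g_j)\to N(g)$.
\end{prop}

\begin{proof}
Identify the unit circle bundles as principal bundles in such a way that $X_j\to X$. We claim that
\begin{equation}\label{est}
\|u\|_{C^k}\le C_k\|u\|_{L^2}
\end{equation}
for all $k$, all large $j$ and all integrals $u$ of $g_j$ without modes below $-1$.

Call a covector $\xi\ne0$ on $SM$ \emph{good} if the localized Fourier transforms of these functions, normalized in $L^2$, decay rapidly in a cone around $\xi$, uniformly in $u$ and in large $j$. This is the definition of the complement of the wave front set, made uniform. The usual non-stationary phase estimates \cite[\S\S8.1--8.3]{H} apply to it, because their constants involve only finitely many derivatives of the vector fields and diffeomorphisms concerned.

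A covector with $\xi(X)\ne0$ is good, since $X_ju=0$. A covector with $\xi(V)<0$ is good, since $u$ has no modes below $-1$. Let $\xi(X)=0$, and let $\xi_s$ be the transport of $\xi$ by the geodesic flow. Then $\xi_s(V)$ is a non-zero solution of the Jacobi equation $y''+Ky=0$. All geodesics of $g$ have conjugate points, so $\xi_s(V)<0$ for some $s$. The function $u$ is invariant under the flow of $X_j$, which converges to that of $X$. So $\xi$ is good too. Compactness of the cosphere bundle now gives (\ref{est}).

By Lemma \ref{poly} the odd integrals of $g_j$ without modes below $-1$ form a 3-dimensional space, spanned by the components of a twistor map $L_j$. By (\ref{est}), orthonormal bases of these spaces subconverge to a basis of the corresponding space for $g$. So $A_jL_j\to L$ for some $A_j\in GL(3,\C)$.

We have $q_j(A_jL_j)=1$ for the quadratic forms $q_j(\z)=A_j^{-1}\z\cdot A_j^{-1}\z$. The six products of components of $L$ are linearly independent, so $q_j\to\z\cdot\z$. After a correction tending to the identity, $A_j\in O(3,\C)$. Then $(A_jL_j)^*\om=\det A_j\,d\alpha_j\to d\alpha$ shows that $\det A_j=1$ for large $j$. The maps $A_jL_j\to L$ are submersions onto embedded spheres, so these spheres converge.
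\end{proof}

\section{Polynomial automorphisms of the quadric}\label{S6}

Let $\ell=a\cdot\z$ with $a\cdot a=0$, and let $k$ be odd. The operator $A\z=a\times\z$ satisfies $A^3=0$. So the Hamiltonian flow of $c\,\ell^k$,
$$
\z\mapsto\exp\bigl(s\,ck\,\ell(\z)^{k-1}A\bigr)\z ,
$$
consists of polynomial automorphisms of $Q$. They preserve $\om$ and commute with $\sigma$. Let $\mathcal G$ be the group that they generate. It preserves the class of admissible spheres.

The powers $\ell^k$ span the harmonic polynomials of degree $k$. So every odd polynomial on $Q$ is a finite sum of the Hamiltonians $c\,\ell^k$. This is an elementary equivariant case of the volume density property, cf.\ \cite{KK}.

Denote by $\N$ the set of spheres that can be joined to $S^2$ by a smooth isotopy of polynomially convex admissible spheres. It is invariant under the connected group $SO(3,\C)$. Polynomial convexity of a compact totally real submanifold persists under small perturbations \cite{F,LW}. Together with the remark ending Section \ref{S1}, this shows:
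\begin{equation}\label{clopen}
\parbox{0.85\textwidth}{\it $\N$ is open in the set of admissible spheres, and closed in the set of polynomially convex admissible spheres.}
\end{equation}
The next proof adapts the scheme of \cite{AL,FR}.

\begin{prop}\label{AL}
Every $N\in\N$ is a limit of spheres $\Phi_j(S^2)$ with $\Phi_j\in\mathcal G$.
\end{prop}

\begin{proof}
Let $N_t$, $0\le t\le1$, be the isotopy from $S^2$ to $N$. Contracting its velocity with $\Im\om$ gives a closed 1-form on $N_t$, which changes sign under $\sigma$ and so has an odd primitive. Thus the isotopy is generated by an odd real Hamiltonian $k_t$ with respect to $\Im\om$. Approximate $k_t$ by a real polynomial in $(t,\Re\z,\Im\z)$ that is odd in $\z$. The new isotopy is close to the old one, so its spheres are admissible and polynomially convex. Hence we may assume that $k_t$ and $N_t$ are real analytic.

The function $ik_t|_{N_t}$ then extends to an odd holomorphic function $H_t$ on a neighbourhood of $N_t$, of a size independent of $t$. Define a holomorphic vector field $v_t$ by $\iota_{v_t}\om=dH_t$. As a real field, $v_t$ is Hamiltonian for $\Im\om$, with Hamiltonian $\Im H_t$. The function $\Im H_t-k_t$ vanishes on the Lagrangian $N_t$, so its Hamiltonian field is tangent to $N_t$. Hence the flow $\psi_t$ of $v_t$ is defined near $S^2$ for $0\le t\le1$, and $\psi_t(S^2)=N_t$.

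Each $N_t$ has a basis of compact, polynomially convex, $\sigma$-invariant neighbourhoods. So we can divide $[0,1]$ into closed intervals $I_i$ and choose such compact sets $C_i$, and a neighbourhood $O$ of $S^2$, with the following property. For $t\in I_i$ the function $H_t$ is holomorphic near $C_i$, and $\psi_t(\overline O)$ lies in the interior of $C_i$.

By the Oka--Weil theorem, $H_t$ is uniformly approximated on $C_i$ by odd polynomials that are piecewise constant in $t$. By the Cauchy and Gronwall inequalities, their flows approximate $\psi_t$ uniformly on $O$. Write each of these polynomials as a sum of terms $c\,\ell^k$. The Lie--Trotter product formula approximates its flow by elements of $\mathcal G$, uniformly on compact sets on which this flow exists. We obtain $\Phi_j\in\mathcal G$ converging to $\psi_1$ uniformly on $O$, and hence with all derivatives on $S^2$.
\end{proof}

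\section{Digression II: Polynomial convexity}\label{S7}

\begin{lem}\label{conv}
The twistor sphere of a Zoll metric is polynomially convex if the metric is of revolution or has positive curvature.
\end{lem}

\begin{proof}
In the first case $\z_3$ is real on $N$, so it is enough to check the fibres of $\z_3|_N$ \cite[Theorem 1.2.16]{St}. By (\ref{NR}) these are points and sets of the form $\{\z_3=t,\ |\z_-|\le c,\ |\z_+|\le(1-t^2)/c\}\cap Q$. They are polynomially convex.

In the second case identify $Q\setminus N$ with $\{0<|z|<1\}\subset\D M$. By (\ref{cx}) the CR structure of the hypersurface $|z|=r$ is spanned by $Y=r\eta+r^{-1}\bar\eta$. We have $[Y,\bar Y]=\frac i2(r^2-r^{-2})KV$, so its Levi form is nowhere zero. The hypersurface is connected and bounds the compact domain $\Omega_r=L(\{|z|\ge r\})$. This domain is strictly pseudoconvex at a point farthest from the origin of $\C^3$, hence at all boundary points.

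Suppose that the hull $\widehat N$ is larger than $N$, and let $r$ be the minimum of $|z|$ on it. Then $\widehat N\subset\Omega_r$ contains a point of $\p\Omega_r$. A local peak function at this point contradicts Rossi's local maximum principle on $\widehat N\setminus N$ \cite{St}.
\end{proof}

Following \cite{LM2}, call an admissible sphere \emph{docile} if it is transverse to all complex lines contained in $Q$. This is an open condition, satisfied by $S^2$. It is shown in \cite{LM2} that every such sphere comes from a Zoll metric, and we call these metrics docile as well.

Identify $Q$ with the complement of the diagonal in $\C P^1\times\C P^1$ by $\z=(1-ab,\,i(1+ab),\,a+b)/(a-b)$. Then $\sigma$ interchanges $a$ and $b$, and
\begin{equation}\label{ab}
\om=\frac{-2i\,da\wedge db}{(a-b)^2},\quad d\z\cdot d\z=\frac{4\,da\,db}{(a-b)^2},\quad
\frac{1+\z\cdot\z'}2=\frac{(a-b')(a'-b)}{(a-b)(a'-b')}.
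\end{equation}
An admissible sphere is docile iff it is the graph $b=\psi(a)$ of an orientation reversing involution without fixed points \cite[Lemma 1 and its proof]{LM2}. We treat these graphs by optimal transport. For the general relation between Lagrangian graphs and transport see \cite{KMW}.

\begin{lem}\label{docile}
Every docile sphere belongs to $\N$.
\end{lem}

\begin{proof}
Let $c(a,b)$ be the logarithm of the chordal distance on $\C P^1$. By (\ref{ab}), $\Im\om=2\,d(d_ac)$. So the graph of a fixed point free diffeomorphism $\psi$ is Lagrangian iff
\begin{equation}\label{pot}
du(a)+d_ac(a,\psi(a))=0
\end{equation}
for some function $u$. For fixed $a$ the map $b\mapsto d_ac(a,b)$ is injective. Hence, if $b'=\psi(a')$, the function $u+c(\cdot,b')$ has the single critical point $a'$. Since this function tends to $-\infty$ at $b'$,
\begin{equation}\label{max}
u(a)+c(a,b')<u(a')+c(a',b')\qquad\text{for }a\ne a'.
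\end{equation}

We first show that a docile sphere $N$ is polynomially convex. Let
$$
k(\z,\z')=\tfrac12(1+\z\cdot\z')=1-\tfrac14(\z-\z')\cdot(\z-\z').
$$
Adding (\ref{max}) to the same inequality with the two points interchanged, we get $|k|<1$ for distinct $\z,\z'\in N$. On $N$ write $db=p\,d\bar a+q\,da$, where $|q|<|p|$. Since $\om|_N$ is real, so is $p/(a-b)^2$. By (\ref{ab}) the form $\Re(d\z\cdot d\z)$ is definite on $N$, and it is positive because $|k|\le1$. So $|k|\le1-\epsilon|\z-\z'|^2$ on $N\times N$ for some $\epsilon>0$.

Orient $N$ so that it is homologous to $S^2$. Then
$$
\int_Nk(\z,\cdot)^n\om=\int_{S^2}k(\z,\cdot)^n\om=\frac{4\pi}{n+1}.
$$
The last equality is elementary for $\z\in S^2$, and it extends to $\z\in Q$ by analyticity. Thus $\frac{n+1}{4\pi}k^n$ is an approximate identity on $N$, as in \cite{BT}. For continuous $f$ the polynomials $\frac{n+1}{4\pi}\int_Nf\,k(\z,\cdot)^n\om$ converge to $f$ uniformly on $N$. So $N$ is polynomially convex.

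It remains to join $N$ to $S^2$ through docile spheres. We use the solution of the reflector problem \cite{GW,W,Lo}. \emph{Let $\nu$ be a smooth positive measure on $\C P^1$. Among the measures on $\C P^1\times\C P^1$ with both marginals $\nu$, exactly one maximizes the integral of $c$. It is carried by the graph of a smooth fixed point free map $\psi_\nu$ that satisfies {\rm(\ref{pot})} with a smooth $u$.} By uniqueness and the symmetry of $c$, the map $\psi_\nu$ is an involution. Having no fixed points, it reverses orientation. So its graph $N_\nu$ is a docile sphere.

By (\ref{max}), any fixed point free diffeomorphism that satisfies (\ref{pot}) and preserves $\nu$ is optimal, and so equals $\psi_\nu$. This has two consequences. First, every docile sphere is some $N_\nu$, since an involution preserves a smooth positive measure. Second, $N_\nu$ depends smoothly on $\nu$. Indeed, $\psi_*\nu=\nu$ is an elliptic Monge--Amp\`ere equation for $u$. Its linearization is in divergence form, with the constants as kernel and cokernel. The implicit function theorem gives solutions for nearby measures, and these are the optimal ones. The required isotopy is $N_{\nu_t}$, where $\nu_t$ is the segment from the round measure to $\nu$.
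\end{proof}

\section{Density among Zoll metrics}\label{S8}

Let $\U$ be the set of Zoll metrics $g$ with $N(g)\in\N$. By Proposition \ref{cont} and (\ref{clopen}), it is open in the space of Zoll metrics. For the same reason, a connected set of Zoll metrics with polynomially convex twistor spheres lies in $\U$ as soon as it meets $\U$. By Lemma \ref{conv} this applies to connected sets of positively curved Zoll metrics. It also applies to the path $g_{th}$, $0\le t\le1$, from the round metric to (\ref{funk}). By Lemma \ref{docile}, $\U$ contains the docile metrics.

Now let $g\in\U$. By Propositions \ref{AL} and \ref{stab} there are metrics $g_j\to g$ with twistor maps $L_j$ taking values in $\Phi_j(S^2)$, where $\Phi_j\in\mathcal G$. Consider
$$
F=\Phi_j^{-1}\circ L_j:\ SM\to S^2\subset\R^3 .
$$
Its components are real integrals of $g_j$. They have no modes below $-\deg\Phi_j^{-1}$, so they are polynomial in momenta. Finally $F^*\om=d\alpha$, which means that $\{F_1,F_2\}=F_3$ and cyclically. We have proved:

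\begin{theorem}\label{global}
Every metric in $\U$ is a limit of superintegrable metrics on $S^2$. The set $\U$ is open in the space of Zoll metrics and contains

{\rm(a)} all docile metrics, in particular all Zoll metrics near the round one;

{\rm(b)} all Zoll metrics of revolution;

{\rm(c)} every connected set of positively curved Zoll metrics that contains a metric from {\rm(a)} or {\rm(b)}.

\noindent The approximating metrics have polynomial integrals $F_1,F_2,F_3$ which, on the unit circle bundle, satisfy $\sum F_i^2=1$ and the commutation relations of $\mathfrak{so}(3)$.
\end{theorem}

\begin{cor}
A metric on $S^2$ sufficiently close to the round one is a limit of superintegrable metrics iff all its geodesics are closed.
\end{cor}

\section{Twistor maps of almost flat discs}\label{S9}

Let $B_\rho=\{|w|<\rho\}$ and $\D_\rho=B_\rho\times\{|z|<1\}$. In this section $g=e^{2\lambda}|dw|^2$ with $\lambda$ supported in $B_3$, and all limits are taken as $\lambda\to0$. The orbits of $X$ over a bounded region cross the transversal $T=\{(ibz,z):b\in\R,\ |z|=1\}$ exactly once.

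For $\lambda=0$ the components of $\Gamma_0=(w-z^2\bar w,\ z)$ are integrals. Define a map $\Theta$ from $\{(W,Z)\in\C^2:Z\ne0\}$ to $Q$ by
$$
\z_-=\frac1Z,\qquad\z_3=\frac W{2iZ},\qquad\z_+=Z+\frac{W^2}{4Z}.
$$
Then $\Theta(W,-Z)=-\Theta(W,Z)$, and $\om_0:=\Theta^*\om=dW\wedge dZ/(2Z^2)$. The composition $L_0=\Theta\circ\Gamma_0$ is a twistor map of the flat metric, with $\z_-=z^{-1}$ and $\z_3=\Im(w\bar z)$. We shall perturb it.

The next lemma, and the injectivity of $\Gamma$ proved after it, are essentially contained in \cite{BMP}. We give the short arguments in the form that we need. The first goes back to \cite{PU,SaU}.

\begin{lem}\label{WZ}
For small $\lambda$ there are integrals $W,Z$ over $\overline B_2$ without negative modes, with $W$ even and $Z$ odd, such that $\Gamma=(W,Z)\to\Gamma_0$ on $\overline\D_2$.
\end{lem}

\begin{proof}
We first show that any family of functions $a\to0$ on $\overline B_3$ is the zero mode of a family of even integrals $v\to0$. Integrating a function $k\in C_c^\infty(B_4)$ along geodesics gives an even integral. Let $A_\lambda k$ be its zero mode. The kernel of $A_\lambda$ is a smooth function divided by the distance. So $A_\lambda$ is an elliptic pseudodifferential operator of order $-1$, which depends continuously on $\lambda$, and $A_0$ is a positive multiple of $(-\Delta)^{-1/2}$ \cite{StU,PU}.

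Take a real $\chi\in C_c^\infty(B_4)$ equal to 1 on $B_3$. On a large flat torus consider
$$
P_\lambda=\chi A_\lambda\chi+(1-\chi)(1-\Delta)^{-1/2}(1-\chi).
$$
The operator $P_0$ is elliptic, self-adjoint and positive, hence an isomorphism $H^s\to H^{s+1}$ for all $s$. The operators $P_\lambda$ are elliptic and converge to $P_0$ in all these norms. So, after extending $a$ to the torus, we can take $k=\chi P_\lambda^{-1}a$.

Now let $f\to0$ be odd and without modes below $-1$. Integrating $f$ along the orbits from $T$ and taking the even part, we get an even $u'\to0$ with $Xu'=f$. Let $\Pi$ be the projection to the non-negative modes. Then $X\Pi u'-f$ has only the mode $-1$, so it equals $e^{-\lambda}z^{-1}e(w)$ with $e\to0$. Solve $\p_{\bar w}a=-e$ near $\overline B_2$ with $a\to0$, and take $v$ as above. Then $X\Pi v=\bar\eta a$. Hence $u=\Pi(u'+v)$ is even, has no negative modes, tends to 0, and solves $Xu=f$ over $\overline B_2$.

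Apply this to $f_1=-X(w-z^2\bar w)$ and $f_2=-z^{-1}Xz$, and let $u^1,u^2$ be the solutions. Put $W=w-z^2\bar w+u^1$ and $Z=z\exp u^2$.
\end{proof}

The map $\Theta\circ\Gamma$ has all the properties of a twistor map, except that it need not pull $\om$ back to $d\alpha$. We correct this by a radial map of $\C^2$. For that we need some geometry of the image of $\Gamma$.

\begin{lem}\label{star}
For small $\lambda$ the map $\Gamma$ is a diffeomorphism of $\D_1$ onto an open set $\W\subset\C^2$. This set contains the segment from $0$ to any point of $\Gamma(\D_{1/8})$.
\end{lem}

\begin{proof}
For $|Z|<1$ we have $\Gamma_0^{-1}(W,Z)=\bigl((W+Z^2\bar W)/(1-|Z|^4),\ Z\bigr)$. So
$$
\W_\rho:=\Gamma_0(\D_\rho)=\{|W+Z^2\bar W|<\rho(1-|Z|^4)\}.
$$
This set is star-shaped with respect to 0. Indeed, it is invariant under multiplication by $e^{i\theta}$, and for $Z=r\ge0$ it is given by
$$
\Bigl(\frac{\Re W}{1-r^2}\Bigr)^2+\Bigl(\frac{\Im W}{1+r^2}\Bigr)^2<\rho^2,
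$$
while the functions $t/(1\mp t^2r^2)$ increase on $[0,1]$.

On the part $|b|\le\frac32$ of $T$ the map $\Gamma_0$ is an embedding. So there are diffeomorphisms $\Psi\to\mathrm{id}$ of $\C^2$ with $\Psi\Gamma=\Gamma_0$ on this part. Write $\Psi\Gamma=(W',Z')$. As $\Gamma$ is constant along the orbits, the functions $W'+Z'^2\bar W'$ and $1-|Z'|^4$ vanish for $|w|\le1$, $|z|=1$. Divided by $1-|z|^4$, they converge on $\overline\D_1$ to $w$ and $1$.

Therefore $\Gamma_0^{-1}\Psi\Gamma$ extends smoothly to $\overline\D_1$ and converges to the identity. It preserves the conditions $|z|=1$ and $|z|<1$. So it embeds $\D_1$, its image contains $\D_{1/2}$, and it maps $\D_{1/8}$ into $\D_{1/4}$. This proves the first claim, and it shows that $\Psi(\W)\supset\W_{1/2}$ and $\Psi\Gamma(\D_{1/8})\subset\W_{1/4}$.

Let $q\in\Gamma(\D_{1/8})$ and $0\le t<1$. Then $t\Psi(q)\in\W_{1/4}$. So the locally Lipschitz function $\frac12(1-|Z|^4)-|W+Z^2\bar W|$ is at least $\frac14(1-t)$ at this point. On the other hand,
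$$
|\Psi(tq)-t\Psi(q)|\le C\,\|\Psi-\mathrm{id}\|_{C^1}(1-t).
$$
Hence $\Psi(tq)\in\W_{1/2}$ for small $\lambda$, and $tq\in\W$.
\end{proof}

\begin{prop}\label{flat}
For small $\lambda$ the metric $g$ has a twistor map $L$ over $\overline B_{1/8}$, and $L\to L_0$.
\end{prop}

\begin{proof}
On the unit circle bundle the closed 2-forms $d\alpha$ and $\Gamma^*\om_0$ are nowhere zero and are annihilated by $X$. So $d\alpha=f\,\Gamma^*\om_0$, where $f$ is an integral. Evaluating on $(\p_w,V)$ we find
$$
f=e^\lambda(Z/z)^2/J,\qquad J=W_wZ_z-W_zZ_w\to1 .
$$
Thus $f$ extends smoothly to $\overline\D_1$, is holomorphic and even in $z$, and tends to 1. Like $W$ and $Z$, it is annihilated by the fields (\ref{cx}). Hence $f=\hat f\circ\Gamma$, where $\hat f$ is holomorphic on $\W$ and even in $Z$.

The chain rule expresses $\hat f_W\circ\Gamma$ and $\hat f_Z\circ\Gamma$ through $f_w$ and $f_z$, with the denominator $J$. Iterating, we see that $\hat f-1$ and all its derivatives are bounded on $\W$ and tend to 0 uniformly.

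Put $c=\hat f(0)$. By Lemma \ref{star} the formula
$$
\tau(q)=\int_0^1\Bigl(\frac{\hat f(tq)}c-1\Bigr)\frac{dt}t
$$
defines a holomorphic function on $\Gamma(\D_{1/8})$, even in $Z$. This function and all its derivatives are bounded and tend to 0 uniformly. So $\tau\circ\Gamma$ extends smoothly to $\overline\D_{1/8}$ and tends to 0. The map $\Lambda(W,Z)=e^\tau(cW,Z)$ satisfies
$$
\Lambda^*\om_0=c\,(1+W\tau_W+Z\tau_Z)\,\om_0=\hat f\,\om_0 .
$$
By continuity $(\Lambda\Gamma)^*\om_0=d\alpha$ on the unit circle bundle. So $L=\Theta\Lambda\Gamma$ is the required map.
\end{proof}

\section{Generic case: local density}\label{S10}

\begin{theorem}\label{local}
Every point of a smooth Riemannian surface has a neighbourhood isometric to an open subset of a Zoll sphere $(S^2,g')$, where $g'$ is a $C^\infty$-limit of superintegrable metrics on $S^2$. In particular, on this neighbourhood the given metric is a $C^\infty$-limit of superintegrable metrics.
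\end{theorem}

\begin{proof}
The statement is invariant under constant rescaling of the metric. Take an isothermal coordinate centred at the point, with $\lambda(0)=0$. After rescaling, the metric near the point is $e^{2\lambda(\epsilon w)}|dw|^2$, $w\in B_2$. Cutting off $\lambda(\epsilon w)$ and letting $\epsilon\to0$, we are in the setting of Section \ref{S9}. Let $L\to L_0$ be the twistor maps of Proposition \ref{flat}.

Fix a metric $g_*$ of the form (\ref{funk}) with $h(x)=x-1$ for $x\ge\frac12$. It is flat on the cap $r<\sqrt3/2$. On this cap $\z_3\circ L_0$ is the Clairaut integral $t$. By Lemma \ref{cap}, after a complex rotation about the third axis, the twistor map $L_*$ of $g_*$ equals $L_0$ on the cap. Its twistor sphere $N_*$ belongs to $\N$ by Theorem \ref{global}.

The image under $L$ of $T\cap\{|b|\le\frac18\}$ is a $\sigma$-invariant annulus, Lagrangian for $\Im\om$. It converges to the band $N_*\cap\{|\z_3|\le\frac18\}$. In an equivariant Weinstein neighbourhood of $N_*$, its part over $|\z_3|<\frac19$ is the graph of a closed 1-form that tends to 0 and changes sign under $\sigma$. On the circle $\z_3=0$ the map $\sigma$ is a rotation. So the period of this form vanishes, and the form has an odd primitive.

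Multiply the primitive by an even cut-off function of $\z_3$, equal to 1 for $|\z_3|\le\frac1{12}$. The graph of the differential of the product is an admissible sphere $N'$, and $N'\to N_*$. Since $L$ is constant along geodesics, $N'$ contains $L(SB_{1/32})$ for small $\epsilon$.

Proposition \ref{stab} gives metrics $g'\to g_*$ on $S^2$ with twistor maps $L'$ onto $N'$. The orbits of the geodesic flow of $g'$ are components of the fibres of the submersion $L'$. So they are closed, and $g'$ is Zoll. As $\U$ is open, $g'$ lies in $\U$ up to scale when $\epsilon$ is small. By Theorem \ref{global}, $g'$ is then a limit of superintegrable metrics.

The discs of $L$ over $B_{1/32}$ have their boundaries on $N'$ and are close to discs of $L_*$. By Proposition \ref{stab} they are discs of $L'$. This defines a smooth map $I$ from $SB_{1/32}$ to the unit circle bundle of $g'$, which commutes with the rotations of the fibres and satisfies $L=L'\circ I$. By the formula for the metric in Lemma \ref{recog}(b), $I$ covers an isometric immersion of $B_{1/32}$ into $(S^2,g')$. It remains to fix a small $\epsilon$ and to restrict to a neighbourhood of the centre on which this immersion is injective.
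\end{proof}

\begin{cor}
For every $k$, the $k$-jets of superintegrable metrics on $S^2$ are dense in the space of $k$-jets of metrics on a surface. A differential invariant that vanishes for all superintegrable metrics vanishes identically.
\end{cor}

Thus criteria of the kind found in \cite{Kr} can exist only for integrals of bounded degree. Applying Theorem \ref{local} at a point where $dK\wedge d|\nabla K|^2\ne0$ (the condition $I_{4b}\ne0$ of \cite{Kr}), we also get:

\begin{cor}
There are superintegrable metrics on $S^2$ without Killing fields.
\end{cor}

\begin{rk}
By \cite{KM}, the degrees of the integrals in Theorem \ref{local} must tend to infinity when the given metric is generic. Our proof gives no estimate of their growth.
\end{rk}

Two points prevent us from extending Theorem \ref{global} to all Zoll metrics. We do not know whether every twistor sphere is polynomially convex. Nor do we know whether the polynomially convex ones all lie in $\N$. For positive curvature the first point is settled by Lemma \ref{conv}, and the second would follow if the positively curved Zoll metrics formed a connected set. This suggests:

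\begin{quote}
{\bf Conjecture.} A metric of positive curvature on $S^2$ is a limit of superintegrable metrics iff it is Zoll.
\end{quote}

\end{document}
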